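# The exact gap threshold in nonuniformly elliptic Schauder theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider scalar integrals $\int F(x,Du)\,dx$ on domains of $\mathbb R^n$, with $(p,q)$-ellipticity, $\alpha$-Hölder dependence on $x$, and no further structure. De Filippis and Mingione proved Schauder estimates for relaxed minimizers when $q/p<1+\alpha/n$. We show that all bounded minimizers of all such integrals have locally Hölder continuous gradient if and only if
$$q\le p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.$$
Equality is allowed, and no hypothesis on the Lavrentiev gap is needed. In particular, every local minimizer is regular in the borderline case $q/p=1+\alpha/n$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and bounded, $n\ge2$. Fix $1<p\le q$, $\alpha\in(0,1]$ and $0\le\mu\le1\le L$, and write $\langle z\rangle=(\mu^2+|z|^2)^{1/2}$. We study
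$$\mathcal F(u,U)=\int_UF(x,Du)\,dx$$
under the assumptions of [DM3]. That is, $F$ is a Carathéodory function, $F(x,\cdot)\in C^1(\mathbb R^n)\cap C^2(\mathbb R^n\setminus\{0\})$, and
$$
\begin{cases}
\langle z\rangle^p\le F(x,z)\le L(\langle z\rangle^p+\langle z\rangle^q),\\
\langle z\rangle^{p-2}I\le\partial_{zz}F(x,z)\le L(\langle z\rangle^{p-2}+\langle z\rangle^{q-2})I\qquad(z\ne0),\\
|\partial_zF(x,z)-\partial_zF(y,z)|\le L|x-y|^\alpha(\langle z\rangle^{p-1}+\langle z\rangle^{q-1}).
\end{cases}\tag{1.1}
$$
The ellipticity ratio may therefore grow like $|z|^{q-p}$ at every point. A scalar function $u\in W^{1,p}_{\rm loc}(\Omega)$ is a *local minimizer* if, for each ball $B\Subset\Omega$, we have $\mathcal F(u,B)<\infty$ and $\mathcal F(u,B)\le\mathcal F(v,B)$ for all $v\in u+W^{1,1}_0(B)$.

Put
$$\gamma=\max\Big\{0,\frac{p-n}{p-1}\Big\},\qquad q_*=p+\frac{\alpha}{1-\gamma}=p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.$$

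### Previous results

Schauder estimates under (1.1) were first proved by De Filippis and Mingione [DM2], for $q/p<1+\alpha^2/(5n^2)$. To our knowledge, the best results for this class are the following two, from their later paper [DM3].

* If $q/p<1+\alpha/n$, then $Du$ is locally Hölder continuous.
* If $u$ is locally bounded, $p\le n$ and $q<p+\alpha\min\{1,p/2\}$, then $Du\in L^t_{\rm loc}$ for every finite $t$.

Both concern minimizers of the relaxed functional, or minimizers of $\mathcal F$ whose Lavrentiev gap vanishes.

More is known under special structure. The double phase integrand $|z|^p+a(x)|z|^q$ has bounded pointwise ellipticity ratio. Its minimizers have Hölder continuous gradient if $q/p\le1+\alpha/n$, or if they are bounded and $q\le p+\alpha$ [CM, BCM]. See [DDH] for recent results at nearly linear growth.

The number $q_*$ is known from the study of the Lavrentiev phenomenon. Following [ELM], Balci, Diening and Surnachev [BDS] constructed double phase functionals with a Lavrentiev gap for $q>q_*$. Absence of the gap for these functionals was proved for $q\le p+\alpha\max\{1,p/n\}$ in [BGS], and Hästö and Ok [HO] recently treated the remaining range for $p>n$. See [BBCLM] for anisotropic integrands.

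### New results

**Theorem 1.** *Assume (1.1) with $q\le q_*$, and let $u$ be a locally bounded local minimizer. Then $Du$ is locally Hölder continuous in $\Omega$. For every ball $B_{2\varrho}\Subset\Omega$,*
$$\|Du\|_{L^\infty(B_\varrho)}\le C\big(n,p,\alpha,L,\varrho,\operatorname{osc}_{B_{2\varrho}}u\big).\tag{1.2}$$
*If moreover $\mu>0$, $\alpha<1$ and $\partial_{zz}F$ is continuous, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$.*

**Corollary 2.** *Assume (1.1). The conclusions of Theorem 1 hold for every local minimizer if $q\le q_*$ and $\frac1p-\frac1q\le\frac1{n-1}$. In particular, they hold whenever $q/p\le1+\alpha/n$.*

The condition $\frac1p-\frac1q\le\frac1{n-1}$ is automatic for $p\ge n-1$. It is the optimal condition for local boundedness under $(p,q)$-growth [Mar, HS].

**Theorem 3.** *Let $n\ge2$, $p>1$, $\alpha\in(0,1]$ and $q>q_*$. There is an integrand on $B_1\times\mathbb R^n$ satisfying (1.1) that has a Hölder continuous local minimizer which is not locally Lipschitz. This integrand is comparable to $|z|^p$, so it has no Lavrentiev gap.*

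Thus $q_*$ is the exact threshold for every $n,p,\alpha$. We have $p+\alpha p/n\le q_*$, with equality only for $p=n$. The bound of [DM3] is therefore enlarged for every $p\ne n$, and the endpoint is reached for every $p$.

For example, bounded minimizers of $\int(|Du|^2+a(x)|\partial_nu|^q)\,dx$, with $0\le a\in C^{0,\alpha}$, are regular for $2\le q\le2+\alpha$ in every dimension. The theorem of [DM3] requires $q<2+2\alpha/n$.

### Method

We use the idea by which De Filippis and Mingione [DM1] reached the borderline case of Calderón–Zygmund estimates for double phase problems: a preliminary self-improvement of gradient integrability makes a critical problem subcritical. Their gain comes from Gehring's lemma and the double phase structure. Without that structure, we proceed in three steps.

1. A $C^{0,\beta}$ bound with any $\beta>\gamma$ implies a Lipschitz bound (Section 4). The point is that high level sets of a difference quotient are disjoint from one of their translates.
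2. Smallness of the critical $C^{0,\gamma}$ seminorm improves the integrability of $Du$ enough to apply the first step (Section 5).
3. A continuity argument in the boundary datum removes the smallness assumption (Section 6).

Comparing a solution with its translates goes back to the Hilbert–Haar theory, and our localization resembles the Ishii–Lions penalization. The level set arguments are in the style of De Giorgi and Stampacchia. Testing with powers of finite differences is also used in [DM3]. The auxiliary Lemmas 3.2, 3.3 and 7.1 are close to known results, in particular those of [HO, HS, BBCLM]. We claim no priority for them, and we prove them in the form we need.

## 2. Preliminaries

We write $[v]_{\beta;U}$ for the $C^{0,\beta}$ seminorm on $U$, with $[v]_{0;U}=\operatorname{osc}_Uv$. Besides basic facts on Sobolev spaces and the maximal function, we use two known results.

**Theorem U** (uniformly elliptic Schauder theory). *If (1.1) holds with $q=p$, then local minimizers have locally Hölder continuous gradient. If moreover $\mu>0$, $\alpha<1$ and $\partial_{zz}F$ is continuous, they belong to $C^{1,\alpha}_{\rm loc}$.*

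This is classical; see [Man]. As stated, it is the case $q=p$ of [DM3, Theorem 1], in which the relaxed functional equals $\mathcal F$.

**Iteration lemma** [G, Lemma 6.1]. *Let $\phi\ge0$ be bounded on $[R/2,R]$, and let $a,b,\lambda\geq 0$. If $\phi(r_1)\le\frac12\phi(r_2)+a(r_2-r_1)^{-\lambda}+b$ whenever $r_1<r_2$, then $\phi(R/2)\le C(\lambda)(aR^{-\lambda}+b)$.*

### Structure conditions

If (1.1) holds with $q\le q_*$, it holds with $(q_*,2L)$ in place of $(q,L)$. In proving Theorem 1 we therefore take $q=q_*$, that is,
$$(1-\gamma)(q-p)=\alpha.\tag{2.1}$$
Put $A=\partial_zF$, $m=\max\{2,p\}$ and $\kappa=\min\{1,p-1\}$. Recall the standard estimate
$$\int_0^1\langle w+\tau(z-w)\rangle^{r-2}d\tau\approx(\mu+|z|+|w|)^{r-2}\qquad(r>1).$$
Together with convexity and (1.1), it gives a constant $\Lambda=\Lambda(n,p,\alpha,L)$ such that

* **(S1)** $|z|^p\le F(x,z)\le\Lambda(1+|z|)^q$ and $|A(x,z)|\le\Lambda(1+|z|)^{q-1}$;
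* **(S2)** $(A(x,z)-A(x,w))\cdot(z-w)\ge\Lambda^{-1}(1+|z|+|w|)^{p-m}|z-w|^m$;
* **(S3)** $|A(x,z)-A(x,w)|\le\Lambda(1+|z|+|w|)^{q-1-\kappa}|z-w|^\kappa$;
* **(S4)** $|A(x,z)-A(y,z)|\le\Lambda|x-y|^\alpha(1+|z|)^{q-1}$.

All a priori estimates below use only (S1)–(S4). Positive constants $c,C$ may always depend on $n,p,q,\alpha,\Lambda$, and we indicate further dependencies. A *solution* in a ball $B$ is a function $u\in W^{1,q}(B)$ with $\int_BA(x,Du)\cdot D\varphi=0$ for all $\varphi\in W^{1,q}_0(B)$.

By convexity, $A(x,z)\cdot z\ge F(x,z)+A(x,z)\cdot\xi-F(x,\xi)$ for all $\xi$. Using (S1) and maximizing over $\xi$, we get
$$A(x,z)\cdot z\ge|z|^p+c|A(x,z)|^{q'}-C,\qquad q'=\frac q{q-1}.\tag{2.2}$$

**Lemma 2.1.** *Let $0<h\le1$, $|x-y|\le2h$, $G\ge1+|z|+|w|$ and $|\zeta|\le h^{1/(1+\kappa)}G$. Then*
$$(A(y,z)-A(x,w))\cdot(z-w-\zeta)\ge cG^{p-m}|z-w-\zeta|^m-Ch^\alpha G^q.$$

*Proof.* Let $\mathcal M=(A(x,z)-A(x,w))\cdot(z-w)$. Since $q-1-\kappa\ge0$ and $|\zeta|^{1+\kappa}\le hG^{1+\kappa}$, convexity and (S3) give
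$$F(x,w)+A(x,w)\cdot(z-2\zeta-w)\le F(x,z-2\zeta)\le F(x,z)-2A(x,z)\cdot\zeta+ChG^q.$$
Also $F(x,z)-F(x,w)\le A(x,z)\cdot(z-w)$. Hence
$$(A(x,z)-A(x,w))\cdot\zeta\le\tfrac12\mathcal M+ChG^q.$$
By this and (S4), the left side in the lemma is at least $\frac12\mathcal M-Ch^\alpha G^q$. Finally, $m\ge p$ and $m\ge1+\kappa$, so (S2) gives
$$\mathcal M\ge cG^{p-m}|z-w|^m\ge cG^{p-m}|z-w-\zeta|^m-ChG^p.\qquad\square$$

### Difference quotients

Let $u\in C^1(\overline{B_R})$ be a solution and $e$ a unit vector. Set
$$\Delta_hu(x)=\frac{u(x+he)-u(x-he)}{2h},\qquad z_\pm(x)=Du(x\pm he).$$
Then $2hD\Delta_hu=z_+-z_-$, and
$$\Delta_{2h}u(x)=\tfrac12\big(\Delta_hu(x+he)+\Delta_hu(x-he)\big).\tag{2.3}$$
For every Lipschitz function $\varphi$ with compact support in $B_{R-h}$, the equation gives
$$\int\big(A(x+he,z_+)-A(x-he,z_-)\big)\cdot D\varphi\,dx=0.\tag{2.4}$$

## 3. Estimates of order zero

This section uses only convexity and the bounds on $F$ in (S1), and $q\ge p$ is arbitrary. A *minimizer on a ball $B$* is a function of finite energy that minimizes $\mathcal F(\cdot,B)$ for its own boundary values. The hypotheses are invariant under the rescaling $u\mapsto u(x_0+R\,\cdot)/R$, $F\mapsto F(x_0+R\,\cdot,\cdot)$.

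**Lemma 3.1.** *Let $u$ be a minimizer on $B$, and let $w=u-\ell$, where $\ell$ is affine and $|D\ell|\le1$. Let $g$ be continuous and piecewise affine, with finitely many pieces, on each of which either $g'\ge1$ or $g\equiv0$. If $\eta$ is Lipschitz, $0\le\eta\le1$ and $\eta=0$ on $\partial B$, then*
$$\int_B\eta^qg'(w)|Du|^p\le C\int_B\big(\eta^qg'(w)+|g(w)|^q|D\eta|^q\big).$$

*Proof.* At a corner of $g$, let $g'$ be the smaller slope. Choose $\tau>0$ with $\tau\sup g'\le1$. Put $v=u-\tau\eta^qg(w)$ and $\theta=\tau\eta^qg'(w)\in[0,1]$. Almost everywhere on $\{\theta=0\}$ we have $Dv=Du$. On $\{\theta>0\}$,
$$Dv=(1-\theta)Du+\theta Z,\qquad Z=D\ell-\frac{q\,g(w)D\eta}{\eta\,g'(w)}.$$
Minimality and convexity give $\int\theta F(x,Du)\le\int_{\{\theta>0\}}\theta F(x,Z)$. Now use (S1) and the fact that $g'(w)\ge1$ on $\{\theta>0\}$. $\square$

Write $T_\omega(s)=\max\{-\omega,\min\{s,\omega\}\}$. The next lemma adapts the truncation estimate from the theory of measure data problems [BG].

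**Lemma 3.2.** *If $u$ is a minimizer on $B_R$ and $|u|\le K$, then*
$$[u]_{\gamma;B_{R/2}}\le C(1+K/R)^{q/(p-1)}R^{1-\gamma}.$$

*Proof.* For $p\le n$ we have $\gamma=0$ and the claim is trivial. Let $p>n$, and rescale to $R=1$. Take $x_0\ne y$ in $B_{1/2}$ and put $\omega=\frac12|u(y)-u(x_0)|$. We may assume $\omega>|y-x_0|$.

For $|\xi|<1$ let $w_\xi(x)=u(x)-u(x_0)-\xi\cdot(x-x_0)$. For fixed $x\ne x_0$, the set $\{\xi:|w_\xi(x)|<\omega\}$ lies in a slab of width $2\omega/|x-x_0|$. Since $n\ge2$,
$$\int_{|\xi|<1}\big|B_1\cap\{|w_\xi|<\omega\}\big|\,d\xi\le C\omega\int_{B_1}\frac{dx}{|x-x_0|}\le C\omega.$$
So we can choose $w=w_\xi$ with $|B_1\cap\{|w|<\omega\}|\le C\omega$.

Apply Lemma 3.1 with $g(s)=s+T_\omega(s)/\omega$ and a standard cutoff equal to $1$ on $B_{1/2}$. We have $\int_{B_1}g'(w)\le C$ and $|g(w)|\le2K+3$. Therefore
$$\int_{B_{1/2}}|DT_\omega(w)|^p\le C\int_{B_{1/2}\cap\{|w|<\omega\}}(1+|Du|^p)\le C(1+K)^q\omega.$$
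Since $w(x_0)=0$ and $|w(y)|>\omega$, Morrey's inequality for $T_\omega(w)$ gives $\omega^p\le C|y-x_0|^{p-n}(1+K)^q\omega$. This is the claim. $\square$

The following lemma, including the choice of cutoff, follows Hirsch and Schäffner [HS].

**Lemma 3.3.** *If $\frac1p-\frac1q\le\frac1{n-1}$, then local minimizers are locally bounded.*

*Proof.* We may assume that $q>p$ and that $u$ is a minimizer on $B_1$. For $k>0$ put
$$k_i=k+1-2^{-i},\quad r_i=\tfrac12(1+2^{-i}),\quad f_i=(u-k_i)_+,\quad Y_i=\int_{B_{r_i}}(f_i^p+|Df_i|^p).$$
Let $d_i=r_i-r_{i+1}$. The radii $r\in(r_{i+1},r_i)$ for which $\int_{\partial B_r}(f_i^p+|Df_i|^p)\le2Y_i/d_i$ form a set of measure at least $d_i/2$. Hence there is a radial cutoff $\eta$, equal to $1$ on $B_{r_{i+1}}$ and to $0$ outside $B_{r_i}$, such that $|D\eta|\le2/d_i$ and $D\eta=0$ a.e. off these spheres. The embedding $W^{1,p}(S^{n-1})\subset L^q(S^{n-1})$ gives
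$$\int f_{i+1}^q|D\eta|^q\le C^{i+1}Y_i^{q/p}.$$
Let $\chi=p(1+1/n)$. Since $f_i>2^{-i-1}$ on $\{u>k_{i+1}\}$, Sobolev's inequality on $B_{r_i}$ gives
$$\int_{B_{r_i}\cap\{u>k_{i+1}\}}(1+f_{i+1}^p)\le C^{i+1}\int_{B_{r_i}}f_i^\chi\le C^{i+1}Y_i^{\chi/p}.$$
Lemma 3.1, with $\ell=0$ and $g(s)=(s-k_{i+1})_+$, now yields $Y_{i+1}\le C^{i+1}(Y_i^{q/p}+Y_i^{\chi/p})$. Both exponents exceed $1$, and $Y_0\to0$ as $k\to\infty$. So for large $k$ we have $Y_i\to0$, and $u\le k+1$ in $B_{1/2}$. The same argument applies to $-u$, with the integrand $F(x,-z)$. $\square$

## 4. The subcritical Lipschitz estimate

In Sections 4–6 we assume (S1)–(S4) and (2.1).

**Proposition 4.1.** *Let $R\le1$ and $\gamma<\beta<1$. If $u\in C^1(\overline{B_R})$ is a solution with $[u]_{\beta;B_R}\le H$, then*
$$\sup_{B_{R/2}}|Du|\le C(\beta,H)+CR^{-1-1/\kappa}.$$

*Proof.* Fix $R/2\le r_1<r_2\le R$ and a unit vector $e$. Put
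$$d=r_2-r_1,\qquad \bar h=(d/8)^{1+1/\kappa},\qquad M(r)=1+\sup_{B_r}|Du|,\qquad M=M(r_2).$$
On $U=B_{r_1+d/2}$ define, for $0<h\le\bar h$,
$$\psi(x)=\frac{4M}d(|x|-r_1)_+,\qquad W_h=\Delta_hu-\psi,\qquad S(h)=\sup_U(W_h)_+.$$
Since $|\Delta_hu|<M$ on $U$, we have $W_h<0$ on $U\setminus B_{r_1+d/4}$. We claim that, for $2h\le\bar h$,
$$S(h)\le S(2h)+CM(h^\alpha M^{q-p})^{1/m}\log(1/h).\tag{4.1}$$

We may assume $S(h)>S(2h)$. For $k\in[S(2h),S(h))$ let $f=(W_h-k)_+$, extended by zero outside $U$. This function is Lipschitz and has compact support in $U$. Put $E_k=\{f>0\}$ and $J(k)=\int f>0$.

*Step 1: the energy inequality.* On $E_k$ we have $2hDf=z_+-z_--\zeta$, where $\zeta=2hD\psi$. Take $G=2M$. Then $|\zeta|\le(4h/d)G\le h^{1/(1+\kappa)}G$, because $h\le\bar h$. By (2.4) with $\varphi=f$ and Lemma 2.1,
$$\int|2hDf|^m\le Ch^\alpha M^{q-p+m}|E_k|.$$
Hölder's inequality gives
$$h\int|Df|\le CM(h^\alpha M^{q-p})^{1/m}|E_k|.\tag{4.2}$$

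*Step 2: disjoint translates.* Suppose both $x+he$ and $x-he$ lie in $E_k$. Then $x\in U$, and by (2.3) and the convexity of $\psi$,
$$W_{2h}(x)\ge\tfrac12\big(W_h(x+he)+W_h(x-he)\big)>k\ge S(2h).$$
This is impossible. Hence $f(x+he)f(x-he)=0$ for all $x$, and so
$$J(k)=\frac12\int|f(x+he)-f(x-he)|\,dx\le h\int|Df|.$$
Sobolev's inequality also gives $J(k)\le C|E_k|^{1/n}\int|Df|$. Combining both with (4.2), we obtain
$$J(k)\le\delta\,|E_k|\min\{1,|E_k|^{1/n}/h\},\qquad \delta=CM(h^\alpha M^{q-p})^{1/m}.$$

*Step 3: integration over levels.* Put $j=J/(\delta h^n)$ and $\nu=|E_k|/h^n$. The last inequality says that $j\le\min\{\nu,\nu^{1+1/n}\}$. In particular, $j\le|B_1|h^{-n}$. The function $J$ is Lipschitz, with $J'(k)=-|E_k|$ a.e. Thus
$$-\delta j'=\nu\ge\max\{j,j^{n/(n+1)}\}.$$
It follows that
$$S(h)-S(2h)\le\delta\int_0^{|B_1|h^{-n}}\frac{ds}{\max\{s,s^{n/(n+1)}\}}\le C\delta\log(1/h),$$
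which is (4.1).

*Step 4: summation over scales.* Let $h_0\le\bar h$, and sum (4.1) over $h=2^{-i}h_0$, $i\ge1$. We have $S(h_0)\le Hh_0^{\beta-1}$, and $W_h\to\partial_eu$ on $B_{r_1}$ as $h\to0$. Since $e$ is arbitrary,
$$M(r_1)\le1+Hh_0^{\beta-1}+CM(h_0^\alpha M^{q-p})^{1/m}\log(1/h_0).\tag{4.3}$$
Let $\beta'=(\beta+\gamma)/2$. If $M\ge1/\bar h$, we may take $h_0=M^{-1/(1-\beta')}$. By (2.1),
$$h_0^{\beta-1}=M^{\frac{1-\beta}{1-\beta'}},\qquad h_0^\alpha M^{q-p}=M^{\frac\alpha{1-\gamma}-\frac\alpha{1-\beta'}}.$$
The first exponent is less than $1$ and the second is negative. So the right side of (4.3) is at most $M/2$ if also $M\ge M_0(\beta,H)$. Since always $M(r_1)\le M$, in every case we have
$$M(r_1)\le\tfrac12M(r_2)+M_0+(8/d)^{1+1/\kappa}.$$
The iteration lemma completes the proof. $\square$

## 5. Self-improvement at the critical exponent

For $\beta=\gamma$ the logarithm in (4.3) defeats the argument, even when $H$ is small. Following the strategy of [DM1], we first gain integrability.

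**Proposition 5.1.** *Let $t>q$ and $b=2+2/\kappa$. There is $\varepsilon=\varepsilon(t)\in(0,1]$, independent of $R$, with the following property. If $R\le1$ and $u\in C^1(\overline{B_R})$ is a solution with $[u]_{\gamma;B_R}\le\varepsilon$, then*
$$\|Du\|_{L^t(B_{R/2})}\le C(t)R^{-b}.$$

*Proof.* The numbers $\varepsilon\le1$ and $c_0\le1/(4b)$ will be chosen at the end. Until then, constants may depend on $t$, but not on $\varepsilon$ or $c_0$.

Fix $R/2\le r_1<r_2\le R$ and a unit vector $e$. Put
$$d=r_2-r_1,\qquad h_0=(c_0d)^b,\qquad X(r)=\int_{B_r}|Du|^t.$$
Note that $h_0\le c_0d\le d/16$. Let $\eta_0$ be a Lipschitz cutoff, equal to $1$ on $B_{r_1}$ and to $0$ outside $B_{r_1+d/2}$, with $|D\eta_0|\le2/d$. Then $\eta=\eta_0^b$ satisfies $|D\eta|\le(2b/d)\eta^{1-1/b}$. For $h\le h_0$ define, extending by zero,
$$V_h=\eta\,\Delta_hu,\qquad f_h=(V_h-1)_+,\qquad I(h)=\int f_h^t.$$
On the support of $\eta$,
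$$|\Delta_hu|\le\varepsilon h^{\gamma-1}\le1/h.\tag{5.1}$$

*Step 1: comparison of two scales.* Let $2h\le h_0$, $f=f_h$ and $\overline V(x)=\frac12(V_h(x+he)+V_h(x-he))$. Then
$$(\overline V(x)-1)_+^t\ge\min_\pm f^t(x\pm he)\ge f^t(x+he)-|f^t(x+he)-f^t(x-he)|.$$
Integrating gives $I(h)\le\int(\overline V-1)_+^t+2h\int|D(f^t)|$. By (2.3),
$$\overline V(x)-V_{2h}(x)=\tfrac12\sum_\pm\big(\eta(x\pm he)-\eta(x)\big)\Delta_hu(x\pm he).$$
Hence $\|\overline V-V_{2h}\|_{L^t}\le C(h/d)X(r_2)^{1/t}$. Both $\overline V$ and $V_{2h}$ have $L^t$ norm at most $X(r_2)^{1/t}$. Therefore
$$I(h)\le I(2h)+C\frac hdX(r_2)+2h\int|D(f^t)|.\tag{5.2}$$

*Step 2: the energy inequality.* On $E=\{f>0\}$ we have $\Delta_hu>1$ and, by (5.1), $\eta>h$. On this set put
$$G=\Delta_hu+|z_+|+|z_-|,\qquad \zeta=-2h\,\Delta_hu\,\frac{D\eta}\eta,\qquad Z=z_+-z_--\zeta.$$
Then $2hDf=\eta Z$. Since $h^{1/b}\le d/(4b)$,
$$|\zeta|\le\frac{4b}dh^{1-1/b}G\le h^{1-2/b}G=h^{1/(1+\kappa)}G.$$
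Let $\sigma=(q-p)/m$, $k=t-q+\sigma$ and $a=q-1-\sigma$. These numbers are positive, and $k+a=t-1$. Taking $\varphi=f^{k+1}$ in (2.4) and using Lemma 2.1, we get
$$\int_Ef^k\eta\,G^{p-m}|Z|^m\le Ch^\alpha\int_Ef^k\eta\,G^q.$$
Now $G^a|Z|=(G^{p-m}|Z|^m)^{1/m}(G^q)^{1-1/m}$, and $f\le\Delta_hu\le G$ on $E$. Hölder's inequality with weight $f^k\eta$ gives
$$2h\int|D(f^t)|\le t\int_Ef^k\eta\,G^a|Z|\le Ch^{\alpha/m}\int_E(\Delta_hu)^kG^q.\tag{5.3}$$

*Step 3: summation over scales.* Consider the maximal function in the direction $e$,
$$N(y)=\sup_{\rho>0}\frac1\rho\int_{-\rho}^\rho(\mathbf 1_{B_{r_2}}|Du|)(y+\tau e)\,d\tau.$$
By the one-dimensional maximal theorem and Fubini's theorem, $\int N^t\le CX(r_2)$.

For $x\in E$ let $N^*=\max_\pm N(x\pm he)$. Then $G\le3N^*$ and $\Delta_hu\le\min\{N^*,\varepsilon h^{\gamma-1}\}$. By (2.1), $\alpha/m=\sigma(1-\gamma)$. Setting $\Theta(s)=\min\{s^\sigma,s^{q-t}\}$, with $\Theta(0)=0$, we find
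$$h^{\alpha/m}(\Delta_hu)^kG^q\le Ch^{\sigma(1-\gamma)}\min\{N^*,\varepsilon h^{\gamma-1}\}^{t-q+\sigma}(N^*)^q=C\varepsilon^\sigma\,\Theta\Big(\frac{h^{1-\gamma}N^*}\varepsilon\Big)(N^*)^t.$$
Since $N^*$ is one of the two values $N(x\pm he)$, (5.3) and a translation give
$$2h\int|D(f^t)|\le C\varepsilon^\sigma\int\Theta\Big(\frac{h^{1-\gamma}N}\varepsilon\Big)N^t.$$
Because $\sigma>0$, $t>q$ and $\gamma<1$, we have $\sup_{s\ge0}\sum_{i\in\mathbb Z}\Theta(2^{-i(1-\gamma)}s)\le C$.

Now sum (5.2) over $h=2^{-i}h_0$, $i\ge1$. By (5.1), $I(h_0)\le Ch_0^{-t}$. We obtain
$$\int_{B_{r_1}}(\partial_eu-1)_+^t\le C(\varepsilon^\sigma+c_0)X(r_2)+Ch_0^{-t}.$$
Summing over $e=\pm e_1,\dots,\pm e_n$ gives
$$X(r_1)\le C(\varepsilon^\sigma+c_0)X(r_2)+C(c_0d)^{-bt}.$$
Choose $\varepsilon$ and $c_0$ so that $C(\varepsilon^\sigma+c_0)\le\frac12$, and apply the iteration lemma. $\square$

**Corollary 5.2.** *There are $\varepsilon_0>0$ and a function $\mathcal L:(0,1]\to(0,\infty)$, depending only on $n,p,\alpha,\Lambda$, such that every solution $u\in C^1(\overline{B_r})$, $r\le1$, satisfies*
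$$[u]_{\gamma;B_r}\le\varepsilon_0\quad\Longrightarrow\quad\sup_{B_{r/4}}|Du|\le\mathcal L(r).$$

*Proof.* Fix $t>q$ with $\beta=1-n/t>\gamma$, and let $\varepsilon_0=\varepsilon(t)$. Proposition 5.1 and Morrey's inequality give $[u]_{\beta;B_{r/2}}\le Cr^{-b}$. Apply Proposition 4.1 on $B_{r/2}$. $\square$

## 6. Removing the smallness assumption

We first show that solutions which are uniformly close are also close in the critical seminorm.

**Lemma 6.1.** *Given $R\le1$, $K>0$ and $\varepsilon>0$, there is $\tau=\tau(R,K,\varepsilon)>0$ with the following property. If $u,v$ are solutions in $B_R$ with $|u|,|v|\le K$ and $|u-v|\le\tau$, then $[u-v]_{\gamma;B_{R/2}}\le\varepsilon$.*

*Proof.* For $p\le n$ take $\tau=\varepsilon/2$. Let $p>n$, so that $m=p$ and $\kappa=1$. In this proof constants may depend on $R$ and $K$. Put $w=u-v$ and $Y=A(x,Du)-A(x,Dv)$.

Test the equation for $u$ with $\eta^qu$, where $\eta$ is a cutoff in $B_R$ equal to $1$ on $B_{7R/8}$. By (2.2) and Young's inequality,
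$$\int_{B_{7R/8}}\big(|Du|^p+|A(x,Du)|^{q'}\big)\le C.\tag{6.1}$$
The same holds for $v$.

Next test $\operatorname{div}Y=0$ with $\eta w$, where now $\eta$ is a cutoff in $B_{7R/8}$ equal to $1$ on $B_{3R/4}$. By (S2) and (6.1), $\int_{B_{3R/4}}|Dw|^p\le C\tau$.

Let $\lambda\ge1$. Use (S3) on the set $\{|Du|+|Dv|\le\lambda\}$. Its complement in $B_{3R/4}$ has measure at most $C\lambda^{-p}$, and there we use (6.1) and Hölder's inequality. This gives
$$\|Y\|_{L^1(B_{3R/4})}\le C\lambda^{q-2}\tau^{1/p}+C\lambda^{-p/q}.\tag{6.2}$$

Finally, let $x_0,y\in B_{R/2}$ and $\omega=|w(y)-w(x_0)|$. Test $\operatorname{div}Y=0$ with $\eta\,T_\omega(w-w(x_0))$, where $\eta$ is a cutoff in $B_{3R/4}$ equal to $1$ on $B_{R/2}$. By (S2),
$$\int_{B_{R/2}}|DT_\omega(w-w(x_0))|^p\le C\omega\|Y\|_{L^1(B_{3R/4})}.$$
Morrey's inequality gives $\omega^p\le C|y-x_0|^{p-n}\omega\|Y\|_{L^1(B_{3R/4})}$. Hence
$$[w]_{\gamma;B_{R/2}}^{p-1}\le C\|Y\|_{L^1(B_{3R/4})}.$$
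To conclude, choose first $\lambda$ large and then $\tau$ small in (6.2). $\square$

Call an integrand *regular* if it satisfies (S1)–(S4) and some positive multiple of it satisfies (1.1) with $(p,q,\mu)$ replaced by $(q,q,1)$, for some constant $L$. This last constant will not enter any estimate.

For a regular integrand and $g\in W^{1,q}(B_R)$, there is a unique minimizer in $g+W^{1,q}_0(B_R)$. It is a solution, and it belongs to $C^1(B_R)$ by Theorem U.

**Proposition 6.2.** *There is $R_0\in(0,\frac14]$, depending only on $n,p,\alpha,\Lambda$, with the following property. Let $R\le R_0$, let $F$ be regular on $B_R$, and let $g\in W^{1,q}(B_R)$ satisfy $|g|\le K$. Then the minimizer $u\in g+W^{1,q}_0(B_R)$ satisfies*
$$\sup_{B_r}|Du|\le C(R,K)\qquad\text{for some }r=r(R,K)>0.$$

*Proof.* For $s\in[0,1]$ let $u_s$ be the minimizer with boundary datum $sg$. The function $(u_s-u_{s'}-K|s-s'|)_+$ belongs to $W^{1,q}_0(B_R)$. Testing the difference of the two equations with it and using (S2), we see that it vanishes. By symmetry,
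$$\|u_s-u_{s'}\|_{L^\infty(B_R)}\le K|s-s'|.\tag{6.3}$$

*The starting point.* For $k\ge0$ put $E_k=\{u_0>k\}$ and $J(k)=\int(u_0-k)_+$. Testing with $(u_0-k)_+$ and using (2.2) gives $\int_{E_k}|Du_0|^p\le C|E_k|$. By the Hölder and Sobolev inequalities, $J(k)\le C|E_k|^{1+1/n}$. Hence $J(0)\le CR^{n+1}$, and $(J^{1/(n+1)})'\le-c$ a.e. on $\{J>0\}$. It follows that $u_0\le CR$. In the same way $u_0\ge-CR$.

Lemma 3.2 now gives $[u_0]_{\gamma;B_{R/2}}\le CR^{1-\gamma}$. We choose $R_0$ so that this is at most the number $\varepsilon_0$ of Corollary 5.2.

*The continuation.* By (6.3), $|u_s|\le K+C$ for all $s$. By (6.3) and Lemma 6.1, there is an integer $N=N(R,K)$ such that
$$[u_{(i+1)/N}-u_{i/N}]_{\gamma;B_{R/2}}\le\varepsilon_0/2\qquad(0\le i<N).\tag{6.4}$$
Put $\rho_0=R/2$. Inductively, let $\rho_{i+1}$ be the largest number in $(0,\rho_i/4]$ such that
$$\mathcal L(\rho_i)(2\rho_{i+1})^{1-\gamma}\le\varepsilon_0/2.$$

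We claim that $[u_{i/N}]_{\gamma;B_{\rho_i}}\le\varepsilon_0$ for $0\le i\le N$. We have proved this for $i=0$. If it holds for some $i<N$, Corollary 5.2 gives $|Du_{i/N}|\le\mathcal L(\rho_i)$ on $B_{\rho_i/4}$. Hence $[u_{i/N}]_{\gamma;B_{\rho_{i+1}}}\le\varepsilon_0/2$, and (6.4) gives the claim for $i+1$.

Since $u=u_1$, one more application of Corollary 5.2 gives $|Du|\le\mathcal L(\rho_N)$ on $B_{\rho_N/4}$. $\square$

## 7. Proofs of Theorem 1 and Corollary 2

Let $F$ satisfy (1.1) with $q=q_*$, and let $u$ be a locally bounded local minimizer. Let $\phi_\varepsilon$ be a standard radial mollifier supported in $B_\varepsilon$.

**Lemma 7.1.** *If $B_{4R}\Subset\Omega$, then $\mathcal F(u*\phi_\varepsilon,B_R)\to\mathcal F(u,B_R)$ as $\varepsilon\to0$.*

*Proof.* Here constants may depend on $u$ and $R$. Let $\varepsilon<\min\{1,R\}$, $x\in B_R$ and $z=(Du*\phi_\varepsilon)(x)$. By Lemma 3.2, $[u]_{\gamma;B_{2R}}<\infty$, so $|z|\le C\varepsilon^{\gamma-1}$. By (2.1),
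$$\varepsilon^\alpha(1+|z|)^{q-p}\le C.$$
Let $|y-x|\le\varepsilon$. By (S4) and the boundedness of $F(\cdot,0)$,
$$|A(y,z)-A(x,z)|\le C(1+|z|)^{p-1},\qquad|F(y,z)-F(x,z)|\le C(1+|z|)^p.$$
The convexity of $F(y,\cdot)$ then gives
$$F(y,Du(y))\ge F(x,z)+A(x,z)\cdot(Du(y)-z)-C(1+|z|)^{p-1}(1+|z|+|Du(y)|).$$
Integrate against $\phi_\varepsilon(x-y)\,dy$. The linear term vanishes, and $|z|\le(|Du|*\phi_\varepsilon)(x)$. Thus
$$0\le F(\cdot,Du*\phi_\varepsilon)\le F(\cdot,Du)*\phi_\varepsilon+C(1+|Du|*\phi_\varepsilon)^p\quad\text{in }B_R.$$
The right side converges in $L^1(B_R)$, and $F(\cdot,Du*\phi_\varepsilon)\to F(\cdot,Du)$ a.e. The generalized dominated convergence theorem applies. $\square$

### The Lipschitz bound

Let $B_{2\varrho}\Subset\Omega$ and $K=\operatorname{osc}_{B_{2\varrho}}u$. After subtracting a constant, $|u|\le K$ on $B_{2\varrho}$. For $0<\delta\le1$ set
$$F_\delta(x,z)=\int F(x,z-\xi)\phi_\delta(\xi)\,d\xi+\delta(1+|z|^2)^{q/2}.$$
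By Jensen's inequality, $F_\delta\ge F$. For $|\xi|\le1$, the quantities $1+|z-\xi|+|w-\xi|$ and $1+|z|+|w|$ are comparable. The added term is convex, is independent of $x$, and satisfies the upper bounds in (S1) and (S3). Hence $F_\delta$ satisfies (S1)–(S4) with a constant $\Lambda(n,p,\alpha,L)$ independent of $\delta$. Moreover $F_\delta(x,\cdot)$ is smooth, and
$$c_\delta(1+|z|)^{q-2}I\le\partial_{zz}F_\delta(x,z)\le C_\delta(1+|z|)^{q-2}I.$$
For the upper bound, use (1.1) when $|z|\ge2$ and differentiate the mollifier when $|z|\le2$. So $F_\delta$ is regular.

Let $x_0\in B_\varrho$, $R=\min\{R_0,\varrho/4\}$ and $B=B_R(x_0)$. For large $j$ put $g_j=u*\phi_{1/j}$, so that $|g_j|\le K$ on $B$. Since $Dg_j$ is bounded, we can choose $\delta_j$ with
$$\int_BF_{\delta_j}(x,Dg_j)\le\mathcal F(g_j,B)+1/j.$$
Let $v_j$ minimize $\int_BF_{\delta_j}(x,Dv)$ in $g_j+W^{1,q}_0(B)$. By Lemma 7.1,
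$$\mathcal F(v_j,B)\le\int_BF_{\delta_j}(x,Dv_j)\le\mathcal F(g_j,B)+1/j\longrightarrow\mathcal F(u,B).$$
A subsequence of $(v_j)$ therefore converges weakly in $W^{1,p}(B)$ to some $v\in u+W^{1,p}_0(B)$. By lower semicontinuity, $\mathcal F(v,B)\le\mathcal F(u,B)$. Since $u$ is a minimizer and $F(x,\cdot)$ is strictly convex, $v=u$.

Proposition 6.2 gives $|Dv_j|\le C(R,K)$ on $B_r(x_0)$, with $r$ independent of $j$. The bound passes to the weak limit. Since $x_0\in B_\varrho$ was arbitrary, (1.2) follows.

### Hölder continuity of the gradient

Let $B\Subset\Omega$ be a ball on which $|Du|\le M$, with $M\ge1$. We modify $F$ for large $z$ to make it uniformly elliptic.

Choose $\chi\in C_c^\infty(B_{3M})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2M}$. Choose a smooth $\vartheta:[0,\infty)\to[0,1]$ that vanishes on $[0,M]$ and equals $1$ on $[2M,\infty)$. Define $\Gamma(z)=\Gamma_0(|z|)$, where $\Gamma_0(0)=\Gamma_0'(0)=0$ and $\Gamma_0''(s)=\vartheta(s)s^{p-2}$. Then $\Gamma$ is smooth and convex, and it vanishes for $|z|\le M$. For $|z|\ge2M$ we have $\Gamma\approx|z|^p$ and $D^2\Gamma\approx|z|^{p-2}I$. Put
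$$\widetilde F(x,z)=F(x,0)+\chi(z)\big(F(x,z)-F(x,0)\big)+\lambda\Gamma(z).$$

For $|z|\le2M$ we have $\widetilde F=F+\lambda\Gamma$. For $2M\le|z|\le3M$, the Hessian of the middle term is bounded, so $\lambda D^2\Gamma$ dominates it if $\lambda$ is large. Also, $F(x,z)-F(x,0)$ is $\alpha$-Hölder in $x$, uniformly for $|z|\le3M$. Thus, for large $\lambda$, the integrand $\widetilde F$ satisfies (1.1) with $q=p$, the same $\mu$ and a larger $L$. If $\partial_{zz}F$ is continuous, so is $\partial_{zz}\widetilde F$.

As a Lipschitz minimizer, $u$ satisfies $\operatorname{div}A(x,Du)=0$ in $B$. Since $A(x,Du)=\partial_z\widetilde F(x,Du)$, convexity shows that $u$ is a local minimizer for $\widetilde F$ in $B$. Theorem U gives the remaining assertions of Theorem 1. $\square$

### Proof of Corollary 2

Apply Lemma 3.3 with the original exponent $q$, and then Theorem 1. If $q/p\le1+\alpha/n$, then $q\le q_*$, because $\frac pn\le\max\{1,\frac{p-1}{n-1}\}$. In that case also $\frac1p-\frac1q\le\frac\alpha{nq}<\frac1{n-1}$. $\square$

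## 8. Proof of Theorem 3

We adapt Meyers' example [Mey]. Its discontinuous coefficient will act only on large gradients, which makes the integrand Hölder continuous in $x$.

Let $q>q_*$ and put
$$a=1-\frac\alpha{q-p}\in(\gamma,1),\qquad b=(1-a)(p-1).$$
Then $b<(1-\gamma)(p-1)\le n-1$, so $k=(n-1)/(n-1-b)$ is positive.

**The minimizer.** Write $x=r\theta$ with $|\theta|=1$, and define
$$u(x)=r^a\theta_1,\qquad P(\theta)=a\theta_1\theta+(e_1-\theta_1\theta),\qquad Q(\theta)=k\theta_1\theta+(e_1-\theta_1\theta).$$
Then $Du=r^{a-1}P$ and $a\le|P|\le1$. So $u$ is Hölder continuous, and $Du$ is unbounded near $0$. Since $(1-a)p=b+1-a<n$, we have $u\in W^{1,p}(B_1)$ and $r^{-b}Q\in L^{p/(p-1)}(B_1)$.

The field $e_1-\theta_1\theta$ is the spherical gradient of $\theta_1$, and $\Delta_{S^{n-1}}\theta_1=-(n-1)\theta_1$. Hence, for $x\ne0$,
$$\operatorname{div}(r^{-b}Q)=r^{-b-1}\big(k(n-1-b)-(n-1)\big)\theta_1=0.$$
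Since $b<n-1$, this identity holds in distributions on $B_1$.

**The integrand.** Fix $\lambda$ so large that the symmetric matrix
$$\mathsf B(\theta)=\lambda\big(I+(k/a-1)\,\theta\otimes\theta\big)-p|P|^{p-2}I$$
is positive definite for all $\theta$. Then
$$\mathsf BP=\lambda Q-p|P|^{p-2}P.\tag{8.1}$$
Let $g$ be smooth and convex on $[0,\infty)$, with $g=0$ on $[0,\frac12]$ and $g'=1$ on $[1,\infty)$. Set
$$\Psi(\theta,z)=(\mathsf BP\cdot P)\;g\bigg(\Big(\frac{\mathsf Bz\cdot z}{\mathsf BP\cdot P}\Big)^{1/2}\bigg).$$
This function is smooth, is convex in $z$, and vanishes for $|z|\le c_0$, for some $c_0>0$. It satisfies
$$\partial_z\Psi(\theta,P)=\mathsf BP,\qquad0\le\Psi\le C|z|,\qquad|\partial_z\Psi|+|\partial_\theta\partial_z\Psi|+|z||\partial_{zz}\Psi|\le C.$$
Since $|z|\ge c_0$ on its support, we also have $\Psi\le C|z|^p$ and $|\partial_{zz}\Psi|\le C|z|^{p-2}$. Define $F(0,z)=|z|^p$ and
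$$F(x,z)=|z|^p+r^{-(1-a)p}\,\Psi(\theta,r^{1-a}z)\qquad(x\ne0).$$
Then $F\approx|z|^p$ and $\partial_{zz}F\approx|z|^{p-2}I$.

**Dependence on $x$.** We have $\partial_zF=p|z|^{p-2}z+\mathcal A$, where $\mathcal A(x,z)=r^{-b}(\partial_z\Psi)(\theta,r^{1-a}z)$. This term vanishes unless $r^{1-a}|z|\ge c_0$. For fixed $z$ it is therefore smooth in $x$, also at the origin. On its support,
$$|\mathcal A|\le Cr^{-b}\le C|z|^{p-1},\qquad|\partial_x\mathcal A|\le Cr^{-b-1}\le C|z|^{p-1+1/(1-a)}.$$
Since $\alpha/(1-a)=q-p$, it follows that
$$|\mathcal A(x,z)-\mathcal A(y,z)|\le C|z|^{p-1}\min\{1,|x-y||z|^{1/(1-a)}\}\le C|x-y|^\alpha|z|^{q-1}.$$
So a constant multiple of $F$ satisfies (1.1) with $\mu=0$.

**Minimality.** By (8.1), $\partial_zF(x,Du)=\lambda r^{-b}Q$. This field is divergence free and belongs to $L^{p/(p-1)}(B_1)$. By convexity, $u$ is a local minimizer. $\square$
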